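\documentclass[12pt]{article}
\usepackage{amsthm,amsfonts,amsmath,dsfont}
\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{THEOREM}[section]
\newtheorem{lm}[thm]{LEMMA}
\newtheorem{cl}[thm]{COROLLARY}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\tr}{{\rm Tr}}
\newcommand{\one}{{\mathds1}}
\newcommand{\Ing}{{\rm Ing}}
\newcommand{\ZY}{{\rm ZY}}
\newcommand{\ex}[1]{\langle #1\rangle}

\begin{document}

\title{{\sc Entropy inequalities that fail under quantum conditioning}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A linear inequality for the Shannon entropy stays true when every term is conditioned on one more random variable, and strong subadditivity stays true when every term is conditioned on a quantum system. We show that this principle fails for the von Neumann entropy. There is a linear inequality that holds for all quantum states and is violated by the entropies of classical random variables conditioned on a quantum system. Such conditional entropies therefore need not be limits of entropies of quantum states. The cause is Bell nonlocality. We realize quantum correlations as leading terms of conditional entropies, in such a way that Ingleton's inequality becomes the Clauser--Horne inequality. It follows that the Zhang--Yeung inequality and infinite families of its extensions fail under quantum conditioning, however much their constants are enlarged. We then use the Data Processing Inequality to prove an unconditioned quantum version of the Zhang--Yeung inequality, which this example violates.
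\end{abstract}

\medskip
\centerline{Key Words: entropy inequality, monotonicity, side information, Bell inequality}
\centerline{MSC: 81P45, 94A17, 81P40}

\section{Introduction}

The linear inequalities for the von Neumann entropy that are in everyday use all come from one monotonicity theorem. They owe much of their usefulness to the fact that they may be applied in the presence of side information. This paper is about the limits of that fact.

All Hilbert spaces are finite dimensional, and logarithms are natural. Given a state on a collection of tensor factors, called {\em parties}, $S(Z)$ is the entropy of its marginal on a set $Z$ of parties. As usual,
$$
S(Y|Z)=S(YZ)-S(Z)\ ,\qquad I(X:Y|Z)=S(X|Z)-S(X|YZ)\ ,
$$
and $D(\rho\|\sigma)=\tr[\rho(\log\rho-\log\sigma)]$. The monotonicity theorem in question is the following consequence \cite{Lind75} of the Lieb Concavity Theorem \cite{Lieb73}. Carlen and Zhang \cite{CZ22} discuss its history and prove many related monotonicity theorems.

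\begin{thm}[Data Processing Inequality]\label{DPI}
For every state $\rho$ and every $\sigma>0$ on $YZ$,
$D(\tr_Y\rho\,\|\,\tr_Y\sigma)\leq D(\rho\|\sigma)$.
\end{thm}

It yields {\em strong subadditivity} and {\em weak monotonicity} \cite{LR73}:
\begin{equation}\label{basic}
I(X:Y|Z)\geq0\qquad{\rm and}\qquad S(X|Y)+S(X|Z)\geq0\ .
\end{equation}
Pippenger \cite{Pip03} showed that the entropy vectors $(S(Z))_Z$ of a given number of parties have a convex cone as their closure. For at most three parties this cone is described by \eqref{basic}, and he asked what happens for more.

Now let $L=\sum_Zc_ZS(Z)$ be a linear form, and let $E$ be one more system. Write $L(\,\cdot\,|E)=\sum_Zc_ZS(Z|E)$. If $E$ is classical, $L(\,\cdot\,|E)$ is an average of values of $L$, so any valid inequality $L\geq0$ may be conditioned on $E$. If $E$ is quantum, $S(Z|E)$ can be negative, for the uninteresting reason that $Z$ is entangled with $E$. We exclude this by taking the parties to be {\em classical random variables with quantum side information}. That is, the state has the form $\sum_xp(x)|x\rangle\langle x|\otimes\rho^x_E$ with $x=(x_1,\dots,x_N)$. Then $Z\mapsto S(Z|E)$ is nonnegative, increasing and submodular, so it satisfies every consequence of \eqref{basic}. One may expect it to satisfy every inequality that the von Neumann entropy satisfies. Our main result is that it does not.

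\begin{thm}\label{main}
There is a linear form $L$ in the entropies of sixteen parties such that $L\geq0$ for all quantum states, while $L(\,\cdot\,|E)<0$ for certain classical random variables with quantum side information $E$.
\end{thm}

Thus the entropies of classical data, conditioned on a quantum memory, can lie outside the closed cone of {\em all} quantum entropy vectors.

The form $L$ is built from a classical inequality. For four parties put
\begin{eqnarray*}
\Ing&=&I(A:B|C)+I(A:B|D)+I(C:D)-I(A:B)\ ,\\
\ZY&=&\Ing+I(A:B|C)+I(A:C|B)+I(B:C|A)\ .
\end{eqnarray*}
The inequality $\Ing\geq0$ is Ingleton's inequality for dimensions of subspaces \cite{Ing71}. It can fail for random variables, but the following holds \cite{ZY98}.

\begin{thm}[Zhang--Yeung]
For any four random variables, $\ZY\geq0$.
\end{thm}

This was the first classical inequality that does not follow from monotonicity and submodularity, and infinitely many more are now known \cite{Mat07,DFZ11,Csi14}. On the quantum side, Linden and Winter \cite{LW05} proved that $I(C:AB)\leq I(C:D)$ whenever $I(A:C|B)$, $I(B:C|A)$ and $I(A:B|D)$ vanish exactly. They conjectured that the three constraints can be moved into the inequality, with suitable constants. Cadney, Linden and Winter \cite{CLW12} found infinitely many constrained inequalities, and suggested that every classical inequality which is a combination of conditional mutual informations might hold for quantum states. Recently Sun \cite{Sun26} gave a five-party counterexample, and Fanizza \cite{Fan26} showed that classical inequalities can be violated without entanglement. These are the closest earlier results, and we claim no priority for the existence of such violations. The first half of Theorem~\ref{main} that we prove shows that, under quantum conditioning, no choice of constants repairs the failure, even in a fixed dimension.

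\begin{thm}\label{noconst}
For every $K>0$ there are random variables $A,B,C,D$, with four values each, and quantum side information $E$ of dimension $256$, such that
\begin{eqnarray}\label{seven}
I(A:B|E)&>&K\big[\,I(A:B|CE)+I(A:C|BE)+I(B:C|AE)\nonumber\\
&&\quad+\,I(A:B|DE)+I(A:D|BE)+I(B:D|AE)+I(C:D|E)\,\big]\ .
\end{eqnarray}
\end{thm}

For classical $E$ this is impossible when $K\geq2$, by the Zhang--Yeung inequality. The proof rests on a general construction, Theorem~\ref{bell}, which turns the outcome probabilities of a Bell experiment into conditional entropies. It turns $\Ing\geq0$ into the Clauser--Horne inequality \cite{CH74}. The extra terms in $\ZY$ vanish when one pair of measurements is perfectly correlated, which is the situation of Bell's original argument \cite{Bell64}.

For the other half, consider sixteen parties $v_i$, where the {\em letter} $v$ is one of $A,B,C,D$ and $1\leq i\leq4$. Write $A=A_1A_2A_3A_4$, and likewise for $B,C,D$. Let $\widehat{v_i}$ be the set of the fifteen parties other than $v_i$, and put
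\begin{equation}\label{Delta}
\Delta=\sum_v\sum_i\Big(2\sum_{j\neq i}S(v_i|v_j)-S(v_i|\widehat{v_i})\Big)\ .
\end{equation}
This linear form measures how far $v_1,\dots,v_4$ are from behaving as four copies of one random variable.

\begin{thm}\label{qzy}
For every quantum state on the sixteen parties,
\begin{equation}\label{qzyeq}
\ZY+45000\,\Delta\geq0\ .
\end{equation}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $L$ be the left side of \eqref{qzyeq}. Take $A,B,C,D,E$ from Theorem~\ref{noconst} with $K=2$, so that $\ZY(\,\cdot\,|E)<0$. Let each $v_i$ be a copy of the random variable $v$. This leaves $\ZY(\,\cdot\,|E)$ unchanged, and every term of $\Delta(\,\cdot\,|E)$ is zero.
\end{proof}

\begin{remark}
Theorem~\ref{main} can only hold for an inequality that is not a consequence of \eqref{basic}. We know of no published unconstrained inequality of this kind, so Theorem~\ref{qzy} is proved here in full. The number of parties and the constant have not been optimized. We do {\em not} decide whether \eqref{basic} describes the cone for four parties. Theorem~\ref{noconst} does show that an inequality of Linden--Winter or Zhang--Yeung type for four parties cannot be proved by any argument that remains valid under conditioning.
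\end{remark}

\section{Supports and submodularity}

We collect three lemmas. The first says that when a state is perturbed, the singular part of the change in entropy depends only on supports. Singularities of this kind were used by Siddhu \cite{Sid21} to study quantum capacities. Perturbations were used by Kaced and Romashchenko \cite{KR13} to show that certain classical constraints cannot be replaced by constants.

\begin{lm}\label{loglm}
Let $\phi$ and $\xi$ be orthogonal unit vectors in ${\cal H}\otimes{\cal K}$. Suppose that the marginals of $\phi$ are $\Pi/r$ and $\Pi'/r$, where $\Pi$ and $\Pi'$ are projections of rank $r$. Then, as $t\downarrow0$, the marginal of $\sqrt{1-t}\,\phi+\sqrt t\,\xi$ on ${\cal H}$ has entropy
$$
\log r+t\log(1/t)\,\big\|\big((\one-\Pi)\otimes(\one-\Pi')\big)\xi\big\|^2+O(t)\ .
$$
\end{lm}

\begin{proof}
Put $s=\sqrt t$, and write the vector as a block matrix with respect to $\Pi$ and $\Pi'$:
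$$
\begin{bmatrix}M&sB\\ sC&sN\end{bmatrix}
=\begin{bmatrix}\one&0\\ sCM^{-1}&\one\end{bmatrix}
\begin{bmatrix}M&0\\0&sN-s^2CM^{-1}B\end{bmatrix}
\begin{bmatrix}\one&sM^{-1}B\\0&\one\end{bmatrix}\ .
$$
Here $M$ is $r^{-1/2}$ times a unitary, up to $O(s)$, and $N$ is the matrix of $((\one-\Pi)\otimes(\one-\Pi'))\xi$. The outer factors are $\one+O(s)$, so they change singular values by factors $1+O(s)$. Hence the marginal has $r$ eigenvalues $1/r+O(s)$. The others are $t\nu_j^2+O(s^3)$, where the $\nu_j$ are the singular values of $N$, padded with zeros.

The small eigenvalues contribute $t\log(1/t)\sum_j\nu_j^2+O(t)$ to the entropy. The large ones have sum $1-O(t)$, so by Taylor's formula at $1/r$ they contribute $\log r+O(t)$.
\end{proof}

\begin{lm}\label{domlm}
Let $Q\neq0$ be a projection on a system containing $YZ$, where $Z$ may be trivial. Suppose that $Q\leq\tau\otimes\one$ for some $\tau\geq0$ on $YZ$ with $\tr_Y\tau\leq\lambda\one$. Then the state $\Theta=Q/\tr\,Q$ satisfies $S(Y|Z)\leq\log\lambda$.
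\end{lm}

\begin{proof}
By continuity we may assume $\tau>0$. Then $\|\tau^{-1/2}Q\|\leq1$, so $\tr[\Theta\tau^{-1}]\leq1$. Jensen's inequality gives $\tr[\Theta\log\tau]\geq0$. Therefore, by Theorem~\ref{DPI},
$$
-S(YZ)\geq D(\Theta_{YZ}\|\tau)\geq D(\Theta_Z\|\tr_Y\tau)\geq-S(Z)-\log\lambda\ .\qedhere
$$
\end{proof}

The third lemma is the submodular part of the classical proof of the Zhang--Yeung inequality \cite{ZY98,MMRV02}. Its proof uses only strong subadditivity, so it may be conditioned on any $E$.

\begin{lm}\label{five}
For any five parties $A,B,C,D,R$,
\begin{equation}\label{five1}
2I(R:A)+2I(R:B)\leq3I(R:ABCD)+I(A:B|C)+I(A:B|D)+I(C:D)\ .
\end{equation}
Equivalently,
\begin{equation}\label{five2}
\Ing+I(A:B|R)+I(A:R|B)+I(B:R|A)+3I(R:CD|AB)\geq0\ .
\end{equation}
\end{lm}

\begin{proof}
Write $i(Z)=I(R:Z)$, which is increasing in $Z$. The inequality $I(A:B|CR)\geq0$ reads $i(AC)+i(BC)\leq i(C)+i(ABC)+I(A:B|C)$. Hence
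$$
i(A)+i(B)\leq i(C)+i(ABCD)+I(A:B|C)\ ,
$$
and the same holds with $D$ in place of $C$. Likewise $I(C:D|R)\geq0$ gives $i(C)+i(D)\leq i(ABCD)+I(C:D)$. The sum of the three inequalities is \eqref{five1}. To pass to \eqref{five2}, use $i(ABCD)=i(AB)+I(R:CD|AB)$ and
$$
2i(A)+2i(B)-3i(AB)=I(A:B)-I(A:B|R)-I(A:R|B)-I(B:R|A)\ .\qedhere
$$
\end{proof}

\section{Proof of Theorem~\ref{noconst} and related results}

\subsection{Bell correlations as conditional entropies}

Let $X_1,\dots,X_N$ be qubits in a pure state $\chi$. For each $i$ let $u_i,v_i$ be unit vectors of $X_i$, and let $P_i,Q_i$ be the projections onto them. For $J\subseteq\{1,\dots,N\}$ define
\begin{equation}\label{fdef}
f(J)=\Big\langle\chi,\Big(\one-\prod_{i\in J}P_i\Big)\Big(\one-\prod_{i\notin J}Q_i\Big)\chi\Big\rangle\ ,
\end{equation}
where an empty product is $\one$. This is a probability in a Bell experiment. The parties in $J$ test $P_i$, the others test $Q_i$, and $f(J)$ is the probability that each of the two groups sees at least one failed test.

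\begin{thm}\label{bell}
There are states on $X_1\cdots X_NE$, with $\dim E=2^N$ and depending on $t>0$, such that for all $J$, as $t\downarrow0$,
\begin{equation}\label{bell1}
S(X_J|E)=t\log(1/t)\,f(J)+O(t)\ .
\end{equation}
There are also random variables $K_1,\dots,K_N$, with four values each, and quantum side information $E'$ of dimension $4^N$, such that
\begin{equation}\label{bell2}
S(K_J|E')=|J|\log2+t\log(1/t)\,f(J)+O(t)\ .
\end{equation}
\end{thm}

\begin{proof}
Introduce qubits $E_i,F_i$, and put $E=E_1\cdots E_N$ and $F=F_1\cdots F_N$. Define
$$
\phi_i=\frac1{\sqrt2}\Big(u_i\otimes|0\rangle_{E_i}|1\rangle_{F_i}+v_i\otimes|1\rangle_{E_i}|0\rangle_{F_i}\Big)\ ,
$$
$$
\phi=\phi_1\otimes\cdots\otimes\phi_N\ ,\qquad\xi=\chi\otimes|0\cdots0\rangle_E|0\cdots0\rangle_F\ .
$$
The unit vectors $\phi$ and $\xi$ are orthogonal. The marginals of $\phi_i$ on $E_i$ and on $F_i$ are $\one/2$. Its marginals on $X_iE_i$ and on $X_iF_i$ are one half of the rank two projections
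$$
P_i\otimes|0\rangle\langle0|+Q_i\otimes|1\rangle\langle1|\qquad{\rm and}\qquad Q_i\otimes|0\rangle\langle0|+P_i\otimes|1\rangle\langle1|\ .
$$
So Lemma~\ref{loglm} applies, with $r=2^N$, to the division into $X_JE$ and $X_{J^c}F$. On vectors in which all $E_i$ and $F_i$ are $0$, the projection $\Pi$ acts as $\prod_{i\in J}P_i$ and $\Pi'$ acts as $\prod_{i\notin J}Q_i$. Thus, in the state $\sqrt{1-t}\,\phi+\sqrt t\,\xi$,
$$
S(X_JE)=N\log2+t\log(1/t)\,f(J)+O(t)\ .
$$
Since $f(\emptyset)=0$, this proves \eqref{bell1}.

For \eqref{bell2} we use the quantum one-time pad. Let the $K_i$ be independent and uniformly distributed over the four Pauli matrices. Apply $K_i$ to $X_i$, and let $E'=X_1\cdots X_NE$. Given $K_J$, the qubits outside $J$ are completely depolarized, so
$$
S(K_JE')=2|J|\log2+S(X_JE)+(N-|J|)\log2\ ,
$$
where $S(X_JE)$ refers to the state before the Pauli matrices are applied. Now subtract the case $J=\emptyset$.
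\end{proof}

We now take four qubits, named $A,B,C,D$. The first two will be the parties of a Bell experiment. For the last two choose $u_C\perp v_C$ and $u_D\perp v_D$, and let $\chi=\chi_{AB}\otimes v_C\otimes u_D$. On $\chi$, the projections $P_C$ and $Q_D$ act as $0$, while $Q_C$ and $P_D$ act as $\one$. Put
$$
a=\one-P_A\ ,\quad a'=\one-Q_A\ ,\quad b=\one-P_B\ ,\quad b'=\one-Q_B\ .
$$
Write $\bar a=\one-a$, and so on, and let $\ex{\,\cdot\,}$ denote the expectation in $\chi_{AB}$. Then \eqref{fdef} gives
$$
\begin{array}{llll}
f(\emptyset)=0\,,&f(A)=\ex a\,,&f(B)=\ex b\,,&f(AB)=1-\ex{\bar a\bar b}\,,\\[2pt]
f(C)=1\,,&f(AC)=1\,,&f(BC)=1\,,&f(ABC)=1\,,\\[2pt]
f(D)=0\,,&f(AD)=\ex{ab'}\,,&f(BD)=\ex{a'b}\,,&f(ABD)=0\,,\\[2pt]
f(CD)=1-\ex{\bar a'\bar b'}\,,&f(ACD)=\ex{b'}\,,&f(BCD)=\ex{a'}\,,&f(ABCD)=0\,.
\end{array}
$$
Let $I_f$ denote mutual information computed with $f$ in place of $S$. From the table,
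\begin{equation}\label{dict}
\begin{array}{ll}
I_f(A:B)=\ex{ab}\ ,&I_f(C:D)=\ex{\bar a'\bar b'}\ ,\\[2pt]
I_f(A:B|C)=0\ ,&I_f(A:B|D)=\ex{ab'}+\ex{a'b}\ ,\\[2pt]
I_f(A:C|B)=\ex{a\bar b}\ ,&I_f(A:D|B)=\ex{a\bar b}+\ex{a'b}\ ,\\[2pt]
I_f(B:C|A)=\ex{\bar ab}\ ,&I_f(B:D|A)=\ex{\bar ab}+\ex{ab'}\ .
\end{array}
\end{equation}
In particular, Ingleton's inequality for $f$ is
$$
\ex{ab}\leq\ex{ab'}+\ex{a'b}+\ex{\bar a'\bar b'}\ .
$$
This is the Clauser--Horne inequality, in the form used in Hardy's paradox \cite{Har93}. The terms that $\ZY$ adds to $\Ing$ have sum $\ex{a\bar b}+\ex{\bar ab}$, the probability that the outcomes $a$ and $b$ differ.

\begin{proof}[Proof of Theorem~\ref{noconst}]
For $0<\gamma<1$ choose $u_A=u_B=|0\rangle$ and
$$
v_A=\sqrt\gamma\,|0\rangle+\sqrt{1-\gamma}\,|1\rangle\ ,\qquad
v_B=-\sqrt\gamma\,|0\rangle+\sqrt{1-\gamma}\,|1\rangle\ ,
$$
$$
\chi_{AB}=\frac{(1-\gamma)|00\rangle+\gamma|11\rangle}{\sqrt{(1-\gamma)^2+\gamma^2}}\ ,\qquad p=\frac{\gamma^2}{(1-\gamma)^2+\gamma^2}\ .
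$$
Then $\chi_{AB}$ is orthogonal to $v_A\otimes v_B$, and
\begin{equation}\label{values}
\ex{ab}=p\ ,\qquad\ex{a\bar b}=\ex{\bar ab}=\ex{\bar a'\bar b'}=0\ ,\qquad\ex{ab'}=\ex{a'b}=\gamma p\ .
\end{equation}
Use the random variables of \eqref{bell2} as $A,B,C,D$, and $E'$ as the side information. The term $|J|\log2$ cancels in every mutual information. By \eqref{dict} and \eqref{values}, the left side of \eqref{seven} is $p\,t\log(1/t)+O(t)$, and the bracket on the right is $4\gamma p\,t\log(1/t)+O(t)$. Choose $\gamma<1/(4K)$, and then $t$ small.
\end{proof}

\subsection{Consequences for other classical results}

\begin{cl}
For every $\alpha>0$ and all real $\beta_1,\dots,\beta_5$, the inequality
$$
\alpha\,\Ing+\beta_1I(A:B|C)+\beta_2I(A:C|B)+\beta_3I(B:C|A)+\beta_4I(A:D|B)+\beta_5I(B:D|A)\geq0
$$
fails for some random variables conditioned on a quantum system.
\end{cl}

\begin{proof}
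Apply Theorem~\ref{noconst} with $K=1+\max_j|\beta_j|/\alpha$.
\end{proof}

Up to the naming of the variables, all of Csirmaz's book inequalities \cite{Csi14} have this form. They include infinite families found by Mat\'u\v s \cite{Mat07} and by Dougherty, Freiling and Zeger \cite{DFZ11}.

Classically, when the three conditional mutual informations of a triple $A,B,C$ are small, nearly all of $I(A:B)$ can be extracted from many independent samples as a variable that $A$ and $B$ both nearly determine \cite{MMRV02}. With quantum side information this fails by an arbitrarily large factor.

\begin{cl}
Take $n$ independent copies of the example in Theorem~\ref{noconst}, and let $R$ be any function of $(A^n,B^n)$. Then
$$
S(R|E^n)\leq\frac nK\,I(A:B|E)+2S(R|A^nE^n)+2S(R|B^nE^n)\ .
$$
\end{cl}

\begin{proof}
Apply \eqref{five1} to the $n$ copies, conditioned on $E^n$. The first term on its right side is $3S(R|E^n)$, and by \eqref{seven} the other three have sum at most $nI(A:B|E)/K$.
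\end{proof}

\begin{remark}
The table of values of $f$ makes sense for any no-signaling correlation. For the Popescu--Rohrlich box \cite{PR94} with $a=b$, $a\neq b'$, $a'\neq b$ and $a'\neq b'$, the function $2f$ differs by an additive set function from the V\'amos polymatroid. This is the function equal to $2$ on single letters, $3$ on pairs other than $CD$, and $4$ on the remaining nonempty sets. By Tsirelson's bound \cite{Tsi80}, no quantum correlation is close to that box. So the construction leaves open whether entropies conditioned on a quantum system obey any linear inequality beyond monotonicity and submodularity.
\end{remark}

\section{Typical subspaces, copies and the proof of Theorem~\ref{qzy}}

Zhang and Yeung proved their inequality by gluing two copies of a distribution along $AB$. Two copies of a quantum state cannot be glued in this way. Moreover, the typical subspaces of overlapping marginals cannot in general be imposed together \cite{Col26}. We shall instead impose each typicality condition on its own copy of the parties, tie the copies together along paths, and pass to a spectral subspace. The resulting state has approximately the entropies of a glued state, which is all that Lemma~\ref{five} requires.

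Fix a state $\rho$ on the sixteen parties. Let $V=\{A,B,C,D\}$. For $J\subseteq V$, let $h(J)$ be the entropy of all parties with letters in $J$. For a set $Z$ of parties, let $[Z]$ be the set of letters occurring in it.

\begin{lm}\label{redlm}
For every set $Z$ of parties, $|S(Z)-h([Z])|\leq\Delta$.
\end{lm}

\begin{proof}
Fix $v_i$, and put $\alpha=\sum_{j\neq i}S(v_i|v_j)$ and $\beta=-S(v_i|\widehat{v_i})$. By weak monotonicity, any two of the three terms of $\alpha$ have nonnegative sum. Hence $\alpha\geq0$, and each term is at most $\alpha$. Let $Y$ contain some $v_j$ but not $v_i$. Then $-\beta\leq S(v_i|Y)\leq\alpha$ by strong subadditivity. In particular $\alpha+\beta\geq0$, so $|S(v_i|Y)|\leq2\alpha+\beta$, which is the summand in \eqref{Delta}. Now add to $Z$, one at a time, the missing parties with letters in $[Z]$.
\end{proof}

Fix $\epsilon>\Delta\geq0$, and let $n\to\infty$. From now on each party is replaced by its $n$-th tensor power, $\rho_Z$ is the marginal of $\rho^{\otimes n}$, and $\psi$ is a purification of $\rho^{\otimes n}$. Put
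$$
\kappa=e^{n\epsilon}\ ,\qquad d_J=e^{nh(J)}\ .
$$
Let $\Pi_Z$ be the spectral projection of $\rho_Z$ for the interval $[\kappa^{-1}d_{[Z]}^{-1},\kappa d_{[Z]}^{-1}]$, with $\Pi_\emptyset=1$. Then $\Pi_Z\leq\kappa d_{[Z]}\rho_Z$ and $\Pi_Z\rho_Z\Pi_Z\leq\kappa d_{[Z]}^{-1}\Pi_Z$. Hence, for $Y\subseteq Z$,
\begin{equation}\label{deg}
\tr\,\Pi_Z\leq\kappa d_{[Z]}\qquad{\rm and}\qquad\tr_{Z\setminus Y}[\Pi_Y\Pi_Z\Pi_Y]\leq\kappa^2\frac{d_{[Z]}}{d_{[Y]}}\,\one\ .
\end{equation}
For two different parties $w,w'$ with the same letter, define the positive contraction
$$
g_{ww'}=\Pi_w\Pi_{w'}\Pi_{ww'}\Pi_{w'}\Pi_w\ .
$$
By \eqref{deg}, both partial traces of $g_{ww'}$, and so also those of $g_{ww'}^2$, are at most $\kappa^2\one$.

Call a sequence of contractions $N$, indexed by $n$, {\em typical} if $\|N\psi-\psi\|\to0$. This is equivalent to $\langle\psi,N\psi\rangle\to1$. Products and adjoints of typical contractions are typical. By Lemma~\ref{redlm} and the law of large numbers, each $\Pi_Z$ is typical.

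\begin{lm}\label{lowlm}
Let $O\subseteq Z$, and let $N$ be a typical contraction acting on $Z$. Then there is a typical projection $G$ acting on $O$ such that
$$
\tr_{Z\setminus O}[N^*N]\geq\kappa^{-3}\frac{d_{[Z]}}{d_{[O]}}\,G\ .
$$
\end{lm}

\begin{proof}
Put $\lambda=\kappa^{-3}d_{[Z]}/d_{[O]}$. Let $G$ be the spectral projection of $\tr_{Z\setminus O}[N^*N]$ for $[\lambda,\infty)$, and let $G'=\one-G$. In the Hilbert--Schmidt norm on $Z$,
$$
\|NG'\Pi_O\|_2^2\leq\lambda\,\tr\,\Pi_O\leq\kappa^{-2}d_{[Z]}\ .
$$
Since $\Pi_Z\rho_Z\Pi_Z\leq\kappa d_{[Z]}^{-1}\one$, it follows that $\|NG'\Pi_O\Pi_Z\psi\|^2\leq\kappa^{-1}\to0$. As $N^*$, $\Pi_O$ and $\Pi_Z$ are typical,
$$
\langle\psi,G'\psi\rangle=\langle\psi,NG'\Pi_O\Pi_Z\psi\rangle+o(1)\to0\ .\qedhere
$$
\end{proof}

\begin{lm}\label{pathlm}
Consider systems arranged in a path with $e$ edges, alternately called inner and outer. Suppose that each edge carries a positive contraction $g$ on its two systems, with both partial traces of $g^2$ at most $\kappa^2\one$. Let ${\cal A}$ and ${\cal B}$ be the products over the inner and the outer edges, and let $W={\cal BA}$. If $T\geq0$ acts on one system $x$ of the path and on systems outside the path, then
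$$
\tr_{\rm path}[W^*TW]\leq\kappa^{2e}\,\tr_xT\ .
$$
\end{lm}

\begin{proof}
By cyclicity it suffices to show that $\tr_{{\rm path}\setminus x}[WW^*]\leq\kappa^{2e}\one$. We shorten the path from its ends. Let $w\neq x$ be an end, with neighbor $w'$ and edge operator $g$. Let $W'$ be the operator for the path without $w$.

If $ww'$ is inner, then ${\cal B}$ does not act on $w$, and $WW^*={\cal BA}^2{\cal B}$ gives $\tr_w[WW^*]\leq\kappa^2W'W'^*$. If $ww'$ is outer and $w'\neq x$, then $W=gW'$ and
$$
\tr_{ww'}[WW^*]=\tr_{w'}\big[W'W'^*\,\tr_wg^2\big]\leq\kappa^2\,\tr_{w'}[W'W'^*]\ .
$$
Since $x$ lies on at most one outer edge, one of these steps is available until the path is either $x$ alone or a single outer edge. In both cases the claim is immediate.
\end{proof}

We can now construct the substitute for the glued state.

\begin{thm}\label{glue}
For all large $n$ there is a state on six systems ${\bf A},{\bf B},{\bf C},{\bf D},{\bf C}',{\bf D}'$ with the following properties, where $\theta=513\,n\epsilon$. First,
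\begin{equation}\label{total}
S({\bf ABCDC}'{\bf D}')\geq n\big(2h(V)-h(AB)\big)-\theta\ .
\end{equation}
Second, let ${\bf U}$ be either ${\bf ABCD}$ or ${\bf ABC}'{\bf D}'$, let $\emptyset\neq J\subseteq V$, and let ${\bf J}$ be the part of ${\bf U}$ with letters in $J$. Then
\begin{equation}\label{upper}
S({\bf J})\leq nh(J)+\theta\qquad{and}\qquad S({\bf U})-S({\bf J})\leq n\big(h(V)-h(J)\big)+\theta\ .
\end{equation}
\end{thm}

\begin{proof}
{\em The systems.} There are thirty stages $k$. The systems ${\bf A},{\bf B}$ are present at all stages, ${\bf C},{\bf D}$ at stages $1,\dots,15$, and ${\bf C}',{\bf D}'$ at stages $16,\dots,30$. Let $J_1,\dots,J_{15}$ list the nonempty subsets of $V$, and put $J_{k+15}=J_k$. Let $V_k$ be the set of letters whose system at stage $k$ was already present at stage $k-1$. Thus $V_1=\emptyset$, $V_{16}=\{A,B\}$, and $V_k=V$ otherwise.

A system with letter $v$ that is present at stages $k_0,\dots,k_1$ is a path
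$$
x_v^{k_0},\ y_v^{k_0},\ x_v^{k_0+1},\ y_v^{k_0+1},\ \dots,\ x_v^{k_1},\ y_v^{k_1},\ z_v\ .
$$
Here $x_v^k$ is a copy of the party $v_3$, and $z_v$ is a copy of $v_4$. The system $y_v^k$ is a copy of $v_1$ for odd $k$ and of $v_2$ for even $k$. The edges $x_v^ky_v^k$ are inner, and the others are outer. Each edge joins copies of two different parties with the same letter, and carries the corresponding operator $g$. The four paths present at any one stage have $180$ edges in all.

At stage $k$, with $z_v$ referring to the path present at that stage, put
$$
F_k=\{x_v^k,y_v^k,z_v:v\in V\}\ ,\qquad O_k=\{y_v^{k-1},z_v:v\in V_k\}\ ,\qquad Z_k=F_k\cup O_k\ ,
$$
and let $O_{31}=\emptyset$. The members of $Z_k$ are copies of distinct parties, so we may identify $Z_k$ with a set of parties. This gives meaning to $\Pi_Y$ for $Y\subseteq Z_k$, and to typicality of operators on $Z_k$. We have $O_{k+1}\subseteq F_k$, and its members represent the same parties at stages $k$ and $k+1$. Also $[Z_k]=V$ and $[O_k]=V_k$.

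\smallskip
{\em The operators.} Let ${\cal A}_k$ be the product of $g$ over the four edges $x_v^ky_v^k$. Let ${\cal B}_k$ be the product of $g$ over the edges $y_v^{k-1}x_v^k$ with $v\in V_k$, and over the edges $y_v^kz_v$ of the paths that end at stage $k$. Writing $x_J^k=\{x_v^k:v\in J\}$, define
$$
M_k=\Pi_{F_k}\Pi_{F_k\cap O_k}\ ,\qquad R_k=\Pi_{x_V^k}\Pi_{x_{J_k}^k}\ ,\qquad N_k=R_k{\cal B}_k{\cal A}_kM_k\ .
$$
Each $N_k$ is a typical contraction on $Z_k$. For $k<l$, the operators $R_k,{\cal B}_k,{\cal A}_k$ do not act on $F_l$, and $R_k$ and ${\cal B}_l$ act on disjoint systems. Hence
$$
N_{30}\cdots N_1=RWM\ ,
$$
where
$$
R=\prod_kR_k\ ,\qquad W=\Big(\prod_k{\cal B}_k\Big)\Big(\prod_k{\cal A}_k\Big)\ ,\qquad M=M_{30}\cdots M_1\ .
$$
The $R_k$ act on disjoint systems, and $W$ is the tensor product over the six paths of the operators in Lemma~\ref{pathlm}. Put
$$
\Omega=W^*R^*RW\ ,\qquad d=\prod_k\frac{d_V}{d_{V_k}}=\frac{d_V^2}{d_{AB}}\ .
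$$
Then $0\leq\Omega\leq\one$ and $\|M\|\leq1$.

\smallskip
{\em The operator $\Omega$ has many large eigenvalues.} The systems in $Z_k\setminus O_k$ are exactly those that appear for the first time at stage $k$. Tracing them out for $k=30,\dots,1$ and using \eqref{deg}, we find
\begin{equation}\label{Mbound}
\tr[M^*M]\leq\kappa^{60}d\ .
\end{equation}
Next define $T_{30}=1$ and $T_{k-1}=\tr_{Z_k\setminus O_k}[N_k^*T_kN_k]$. Then $T_k$ acts on $O_{k+1}$, and $T_0$ is the number $\tr[M^*\Omega M]$. Suppose that $T_k\geq c_kG_k$ with $G_k$ a typical projection on $O_{k+1}$. Lemma~\ref{lowlm}, applied to $G_kN_k$, gives
$$
T_{k-1}\geq c_k\,\kappa^{-3}\frac{d_V}{d_{V_k}}\,G_{k-1}
$$
with $G_{k-1}$ a typical projection on $O_k$. Since $O_1=\emptyset$, the last projection $G_0$ is $0$ or $1$, and so it is $1$ for large $n$. Therefore
\begin{equation}\label{Tbound}
\tr[M^*\Omega M]\geq\kappa^{-90}d\ .
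\end{equation}
Let $\mu=\frac12\kappa^{-150}$, and let $Q$ be the spectral projection of $\Omega$ for $[\mu,1]$. From $\Omega\leq\mu\one+Q$ and $MM^*\leq\one$ we get $\tr[M^*\Omega M]\leq\mu\,\tr[M^*M]+\tr\,Q$. By \eqref{Mbound} and \eqref{Tbound},
$$
\tr\,Q\geq\tfrac12\kappa^{-90}d\ .
$$
The required state is $Q/\tr\,Q$. Its entropy is $\log\tr\,Q$, which proves \eqref{total} for large $n$.

\smallskip
{\em The upper bounds.} Given ${\bf U}$ and $J$, choose the stage $k$ at which ${\bf U}$ is present and $J_k=J$. Let $W_{\bf U}$ and $W_{\bf J}$ be the factors of $W$ belonging to those paths. All the other factors of $W$ and of $R$ are contractions, and $R_k^*R_k\leq\Pi_{x_J^k}$. Hence $\Omega\leq\tau\otimes\one$ and $\Omega\leq\tau'\otimes\one$, where
$$
\tau=W_{\bf U}^*R_k^*R_kW_{\bf U}\qquad{\rm and}\qquad\tau'=W_{\bf J}^*\Pi_{x_J^k}W_{\bf J}\ .
$$
Apply Lemma~\ref{pathlm} to each path that is traced out, and then use \eqref{deg}. This gives
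$$
\tr_{{\bf U}\setminus{\bf J}}\,\tau\leq\kappa^{362}\frac{d_V}{d_J}\,\one\qquad{\rm and}\qquad\tr\,\tau'\leq\kappa^{361}d_J\ .
$$
Since $Q\leq\Omega/\mu=2\kappa^{150}\Omega$, Lemma~\ref{domlm} gives \eqref{upper} with error at most $512\,n\epsilon+\log2$. This is at most $\theta$ for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{qzy}]
Take the state of Theorem~\ref{glue}. Let ${\bf U}$ and ${\bf J}$ be as in \eqref{upper}, and let ${\bf U}'$ be the other of the two sets of four systems. By strong subadditivity,
$$
S({\bf ABCDC}'{\bf D}')\leq S({\bf J})+\big[S({\bf U})-S({\bf J})\big]+\big[S({\bf U}')-S({\bf AB})\big]\ .
$$
Combining this with \eqref{total} and \eqref{upper}, we find $|S({\bf J})-nh(J)|\leq3\theta$. In the same way,
$$
I({\bf C}':{\bf CD}|{\bf AB})\leq I({\bf C}'{\bf D}':{\bf CD}|{\bf AB})\leq3\theta\ .
$$
Now apply \eqref{five2} to ${\bf A},{\bf B},{\bf C},{\bf D}$, with $R={\bf C}'$. The last term is at most $9\theta$. The others consist of $26$ entropies, each of a part of ${\bf ABCD}$ or of ${\bf ABC}'{\bf D}'$. Replacing each of them by the corresponding $nh(J)$ gives $n$ times the value of $\ZY$ for $\rho$. Hence
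$$
n\,\ZY+87\,\theta\geq0\ ,\qquad{\rm that\ is,}\qquad\ZY\geq-44631\,\epsilon\ .
$$
Let $\epsilon$ decrease to $\Delta$.
\end{proof}

\begin{remark}
The proof uses that the operators $R_k$ act on disjoint systems. If every entropy were conditioned on $E$, then every $R_k$ would also have to act on $E$, which cannot be copied. Theorem~\ref{noconst} shows that this difficulty cannot be removed by a different proof.
\end{remark}

\end{document}
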